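# Exponential mixing of finite-horizon dispersing billiards in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite-horizon dispersing billiard with disjoint $C^3$ scatterers, in any dimension, is ergodic and mixes exponentially, both as a map and as a flow. The associated periodic Lorentz gas converges to a nondegenerate Brownian motion. No assumption on the complexity of the singularities is made. In dimension $d\ge3$, exponential mixing was previously not known for any such table.

## 1. Introduction

### 1.1 Results

Let $d\ge2$ and let $\mathbb L\subset\mathbb R^d$ be a lattice. A *table* is an $\mathbb L$-periodic, locally finite family of pairwise disjoint compact convex bodies, the *scatterers*. Their boundaries are $C^3$ with positive definite second fundamental form. We always assume *finite horizon*: every line meets the interior of a scatterer.

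A particle moves at unit speed outside the scatterers and reflects specularly. Modulo $\mathbb L$ this defines the billiard flow $\Phi^t$ on a subset $\Omega$ of $(\mathbb R^d/\mathbb L)\times\mathbb S$, where $\mathbb S=S^{d-1}$. It preserves the normalized volume $\mathrm{vol}$. With $\mathbf n$ the outward normal, the collision map $T$ acts on
$$M=\{x=(q,v): q\in\partial K\text{ for a scatterer }K,\ v\in\mathbb S,\ c(x):=\langle v,\mathbf n(q)\rangle>0\}/\mathbb L .$$
It preserves the probability measure $d\mu\propto c\,dq\,dv$. The flow is the suspension of $T$ by the flight length $\tau$.

Let $K_i(x)$ be the scatterer hit at time $i$. The *symbol* $a_i(x)$ is the pair $(K_i,K_{i+1})$ modulo $\mathbb L$. There are finitely many symbols. The *past* is $(a_i)_{i<0}$ and the *future* is $(a_i)_{i\ge0}$.

**Theorem A.** *For every table there are $C$ and $\theta<1$ such that, for all $k,l,n\ge1$,*
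$$\sum_{A,B}|\mu(A\cap B)-\mu(A)\mu(B)|\le C\theta^n .$$
*Here $A$ runs over the cylinders defined by $a_{-k},\dots,a_{-1}$ and $B$ over those defined by $a_n,\dots,a_{n+l}$. The map $T$ is Bernoulli, and its correlations decay exponentially for Hölder observables.*

**Theorem B.** *For every table and $\alpha\in(0,1]$ there are $C$ and $\theta<1$ such that, for all $\alpha$-Hölder $f,g$ on $\Omega$ and $t\ge0$,*
$$\Big|\int f\cdot g\circ\Phi^t\,d\mathrm{vol}-\int f\,d\mathrm{vol}\int g\,d\mathrm{vol}\Big|\le C\theta^t\|f\|_{C^\alpha}\|g\|_{C^\alpha}.$$

**Theorem C.** *Let $q(t)\in\mathbb R^d$ be the position of the particle, with any absolutely continuous initial law in phase space. As $R\to\infty$, the process $R^{-1/2}q(Rt)$ converges in law to a Brownian motion with positive definite covariance.*

### 1.2 Previous results

For $d=2$ the basic theorems are due to Sinai [Si] (ergodicity), Bunimovich and Sinai [BS] (Brownian limit), and Young [Yo] (exponential mixing of the map). Exponential mixing of the planar flow was the stated goal of Baladi and Gouëzel [BG]. It was proved by Baladi, Demers and Liverani [BDL].

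For $d\ge3$, the early works [SC, Ch] predate the discovery that singularity sets need not be smooth [BCST1, BCST2]. The best results since then are the following.

* Ergodicity holds for algebraic scatterers [BCST1], and under a hypothesis on the complexity of the singularities [BBT]. See also [Ba] for typical very smooth scatterers. The general case is Open Problem 3 in [De].
* Bálint and Tóth [BT1] proved exponential mixing and the central limit theorem for the map, assuming that complexity grows more slowly than the weakest expansion. A condition of the same kind governs the spectral bound in [BG].
* That hypothesis fails for some tables [BT2]. As Nándori and Tóth stress in [NT, §1.2], it is not known whether any table satisfies it.

For $d\ge3$, Theorems A and C remove the hypothesis. To my knowledge Theorem B was not known even conditionally. The theorems apply, for instance, to the explicit tables of [Es, NT]. Section 6 constructs Banach spaces with a spectral gap, of the kind asked for in [DL2, Problem 8.12]. We do not treat corners or infinite horizon.

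### 1.3 The idea

Near an orbit with $k$ tangencies there can be exponentially many branches, since each tangency can be a hit or a miss. But on a wave front of diameter $\varepsilon$, such a hit has cosine about $\sqrt\varepsilon$, so it expands volume by about $\varepsilon^{-1/2}$. The image of each branch has bounded volume. Hence the points with more than $2(d-1)$ such hits form a negligible fraction of the front, and only polynomially many branches matter. To exploit this, we keep fronts cut into round pieces and extend branches by letting rays pass slightly through scatterers.

Several tools are adapted from earlier work: monotone quadratic forms [LW], standard pairs [CD], norms comparing nearby leaves [DL1], and the Hopf–Sinai argument. For the flow we use cancellations from the contact form [Do, Li] at the scale $|b|^{-1/2}$, as in [Ts]. All the billiard estimates are proved here. Besides textbook analysis, we use the following results.

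* **(E1)** [He] Let $U$ be a bounded operator. If $\|U^nF\|\le\theta^n\|F\|+\|\mathcal K_nF\|$ for all $n$, with each $\mathcal K_n$ compact, then its essential spectral radius is at most $\theta$.
* **(E2)** [RS] The past and future tail $\sigma$-algebras of a stationary finite-alphabet process agree modulo null sets. If they are trivial, the process is mixing.
* **(E3)** [FO] A process satisfying the inequality of Theorem A is Bernoulli.
* **(E4)** [KP, Zw] A bounded, centred, stationary $\mathbb R^d$-valued sequence with exponentially small strong mixing coefficients satisfies the functional central limit theorem, under any absolutely continuous initial law.

## 2. Geometry

Put $m=d-1$. Constants $C$ depend only on the table. We write $P_v$ for the orthogonal projection onto $v^\perp$, and $|\cdot|$ also for Lebesgue measure on $\mathbb S$. The symbol $\Delta$ means an unprimed quantity minus the primed one. The involution $I(q,v)=(q,2c\,\mathbf n-v)$ preserves $\mu$, conjugates $T$ to $T^{-1}$, and exchanges past and future.

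Let $\tau_*$ be the least distance between scatterers. By compactness there are $\tau^*,\delta_*>0$ such that every segment of length $\tau^*$ reaches depth $2\delta_*$ in some scatterer. There is also $\kappa>0$ with
$$\langle\mathbf n(q),q-q'\rangle\ge\kappa|q-q'|^2\qquad(q,q'\in\partial K).\tag{1}$$

### 2.1 Paths

A *word* of length $n$ is a sequence of scatterers $(K_0,\dots,K_n)$ with $K_i\ne K_{i+1}$. A *path* with this word is a sequence $x_i=(q_i,v_i)$, with $q_0\in K_0$, $q_i\in\partial K_i$ for $i\ge1$, and $v_i\in\mathbb S$, such that
$$q_{i+1}=q_i+\tau_iv_i,\qquad v_{i+1}=v_i+2c_{i+1}\mathbf n_{i+1},\qquad c_{i+1}=-\langle v_i,\mathbf n_{i+1}\rangle>0.\tag{2}$$
Here $\tau_i>0$ and $\mathbf n_i=\mathbf n(q_i)$. The segments may cross scatterers, but only at depth less than $\delta_*$. A path is *real* if $x_0\in M$ and its open segments miss all scatterers.

We have $\tau_*\le\tau_i\le\tau^*$, so paths from a given $K_0$ have at most $C^n$ words. There are $k_*,c_*>0$ such that among any $k_*$ consecutive $c_i$ one is at least $c_*$. Otherwise the path would stay $\delta_*$-close to a segment of length $\tau^*$.

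For two paths with the same word put $e_i=|x_i-x_i'|$.

**Lemma 1.** *For each $A\ge0$ there are $C$ and $\lambda\in(1,2]$ with the following property. If two paths with the same word satisfy $|\Delta q_0|\le\delta+A|\Delta v_0|$ and $\langle\Delta q_0,\Delta v_0\rangle\ge-\delta|\Delta v_0|$, then*
$$e_i\le C\big(\lambda^{-i}\delta+\lambda^{i-n}|\Delta v_n|\big)\qquad(0\le i\le n).$$

*Proof.* Put $D_i=\langle\Delta q_i,\Delta v_i\rangle$. For unit vectors, $\langle\tau v-\tau'v',v-v'\rangle=\frac12(\tau+\tau')|v-v'|^2$. So (1) and (2) give
$$D_{i+1}-D_i\ge\tau_*|\Delta v_i|^2+2\kappa c_{i+1}|\Delta q_{i+1}|^2.\tag{3}$$
Next, $\Delta q_{i+1}=(\Delta\tau_i)v_i+O(e_i)$. Since $2c_{i+1}=|v_{i+1}-v_i|$, we have
$$\langle\Delta\mathbf n_{i+1},v_i\rangle=-\Delta c_{i+1}+O(e_i)=O(e_i+|\Delta v_{i+1}|).$$
Therefore
$$2\kappa|\Delta q_{i+1}|^2\le\langle\Delta\mathbf n_{i+1},\Delta q_{i+1}\rangle\le C(|\Delta q_{i+1}|+e_i)(e_i+|\Delta v_{i+1}|),$$
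which gives $e_{i+1}\le C(e_i+|\Delta v_{i+1}|)$.

Each $i$ lies at most $k_*$ steps after an index $j$ with $j=0$ or $c_j\ge c_*$. At such an index, $|\Delta q_j|$ is controlled by the hypothesis or by (3). Fix $l$ and put $w_i=\lambda^{-2|i-l|}$. Uniformly in $\lambda\le2$ we obtain
$$\sum_iw_ie_i^2\le C\Big(\sum_{i<n}w_i(D_{i+1}-D_i)+w_0\delta^2+w_n|\Delta v_n|^2\Big).$$
Summing by parts bounds the sum on the right by
$$w_ne_n|\Delta v_n|+w_0e_0\delta+(\lambda^2-1)\sum_iw_ie_i^2 .$$
For $\lambda$ close to $1$ the terms containing the $e_i$ can be absorbed on the left. This leaves $e_l^2\le C(w_0\delta^2+w_n|\Delta v_n|^2)$. ∎

### 2.2 Fronts

Fix a word and a *source* $q_0\in\partial K_0$. By Lemma 1 with $A=\delta=0$, the map $v_0\mapsto v_n$ is a diffeomorphism between open subsets of $\mathbb S$. The endpoints of the paths therefore form a $C^1$ graph $x(v)=(q(v),v)$, which we call a *front*. By Lemma 1 and (3), any two points of a front satisfy
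$$|\Delta q|\le A_0|\Delta v|,\qquad\langle\Delta q,\Delta v\rangle\ge0,\tag{4}$$
with $A_0$ depending only on the table. From now on $\lambda$ is the constant of Lemma 1 for $A=A_0$.

The *real part* of a front consists of the endpoints of real paths. For $n=0$ the front is a *point source* $\{q_0\}\times\mathbb S$, whose real part is a hemisphere.

Let $G=dq/dv$, regarded as a $d\times d$ matrix with $Gv=0$, and let $R=P_vG$. Along a path from a source, write $G_i,R_i$ for these matrices at time $i$, and put $j_i=|\det\partial v_{i-1}/\partial v_i|$.

**Lemma 2.** *We have $j_i=c_ig_i$ with $C^{-1}\le g_i\le C$. Suppose two paths from sources have words ending in the same $(K_0,\dots,K_n)$, and index those last collisions by $0,\dots,n$. Then for $1\le i\le n$,*
$$\|\Delta R_i\|+\|\Delta G_i\|+|\Delta\log g_i|\le C\Big(\lambda^{-2i}\|\Delta R_0\|+\sum_{l=0}^i\lambda^{2(l-i)}e_l\Big).$$

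*Proof.* Let $S$ be the shape operator, regarded as a symmetric matrix with $S\mathbf n=0$. It is Lipschitz in $q$. Differentiating (2) gives
$$\dot q_i=\dot q_{i-1}+\tau\dot v_{i-1}+\dot\tau v_{i-1},\qquad\dot v_i=\dot v_{i-1}+2cS\dot q_i+2\dot c\,\mathbf n,\tag{5}$$
where $\tau=\tau_{i-1}$, the quantities $c,S,\mathbf n$ are taken at time $i$, and $\dot c=-\langle\dot v_{i-1},\mathbf n\rangle-\langle v_{i-1},S\dot q_i\rangle$.

Along a front, the first equation gives
$$\dot v_{i-1}=(R_{i-1}+\tau)^{-1}P_{v_{i-1}}\dot q_i ,$$
and the inverse is bounded by (4). The second then reads $\dot v_i=H\dot q_i$, where $H:\mathbf n^\perp\to v_i^\perp$ is a Lipschitz function of $(x_{i-1},x_i,R_{i-1})$. Its inverse is $G_i$, which is bounded by (4). The map $P_{v_{i-1}}:\mathbf n^\perp\to v_{i-1}^\perp$ has Jacobian $c_i$. This proves the first claim. It also shows that $G_i$ and $\log g_i$ are Lipschitz functions of $(x_{i-1},x_i,R_{i-1})$, so it remains to bound $\Delta R_i$.

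Take variations of the two paths along their fronts with $|\dot v_i|=|\dot v_i'|=1$. By Lemma 1 they have size $O(\lambda^{l-i})$ at time $l\le i$. Put $\omega_l=\langle\dot q_l,\dot v_l'\rangle-\langle\dot q_l',\dot v_l\rangle$. By (5),
$$\begin{aligned}\omega_l-\omega_{l-1}={}&\Delta\tau\langle\dot v_{l-1},\dot v'_{l-1}\rangle+\dot\tau\langle v_{l-1},\dot v'_{l-1}\rangle-\dot\tau'\langle v'_{l-1},\dot v_{l-1}\rangle\\&-2\langle\Delta(cS)\dot q_l,\dot q_l'\rangle+2\dot c'\langle\dot q_l,\mathbf n'\rangle-2\dot c\langle\dot q_l',\mathbf n\rangle.\end{aligned}$$
Since $\dot v\perp v$ and $\dot q\perp\mathbf n$, this is $O\big((e_{l-1}+e_l)\lambda^{2(l-i)}\big)$.

For two variations of one path, $\omega_l$ is thus constant. It vanishes at the source, so $R$ is symmetric. In general, therefore,
$$\omega_l=\langle\Delta R_l\,\dot v_l,\dot v_l'\rangle+O(e_l|\dot v_l||\dot v_l'|).$$
Summing the increments from $0$ to $i$ gives the bound on $\Delta R_i$. ∎

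Lemmas 1 and 2 have three consequences.

* **(F1)** On every front, $R$ is Lipschitz in $v$, with a uniform constant.
* **(F2)** If two fronts have the same last $l$ symbols, then $\|\Delta G(v)\|+\|\Delta R(v)\|\le C\lambda^{-l}$ wherever both are defined. (Take $\delta=\operatorname{diam}K_0$ in Lemma 1.)
* **(F3)** On any front, the real points whose next $k$ collisions satisfy $c_1\cdots c_k\le u$ occupy a set of velocities of measure at most $C^ku$.

For (F3), note that for each of at most $C^k$ words the map $v_0\mapsto v_k$ is injective into $\mathbb S$. On the set in question its inverse has Jacobian $J=j_1\cdots j_k\le C^ku$.

### 2.3 Distance to the singularities

Put $h(x)=0$ if the ray from $x\in M$ first meets a scatterer tangentially. Otherwise let $h(x)$ be the minimum of $c(Tx)^2$ and the distance from the flight segment to the scatterers other than the two at its ends. Where $h>0$, it is continuous and $T$ is a local diffeomorphism.

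For a scatterer $K$ not containing $q$, let $h_K(q,v)$ be the minimum over $t\ge0$ of the signed distance from $q+tv$ to $\partial K$, negative inside $K$. For $K$ within bounded distance of $q$, the function $h_K$ is Lipschitz. Near its zero set the minimum is nondegenerate, so $h_K$ is $C^1$ there, with
$$dh_K=\langle\zeta,dq+t\,dv\rangle,\qquad\zeta\perp v,\quad|\zeta|=1,\quad t\ge\tau_*/2.\tag{6}$$
Comparison with inner and outer tangent balls shows that a ray entering $K$ with cosine $c$ satisfies
$$C^{-1}c^2\le-h_K\le Cc^2.\tag{7}$$

**Lemma 3.** *For any front and any ball $B\subset\mathbb S$ of radius $\varrho$, the velocities $v\in B$ of real points with $h(x(v))\le\eta$ have measure at most $C\eta\varrho^{m-1}$.*

*Proof.* We may assume that $\varrho$ is small and $\eta\le\varrho$. If $h\le\eta$, then $|h_K|\le C\eta$ for one of boundedly many $K$. Fix $K$ and one such point $x$ over $B$, and let $\zeta$ be its vector in (6).

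Take two points of the front over $B$ whose $\Delta v$ makes a small angle with $\zeta$. By (4) and (6), $\Delta h_K\ge\tau_*|\Delta v|/8$. So in the chart $P_{v(x)}$, each line parallel to $\zeta$ meets $\{|h_K|\le C\eta\}$ in a set of diameter $O(\eta)$. Apply Fubini's theorem. ∎

**Lemma 4.** *There is $C_1\ge1$ with the following property. Let two fronts on the same scatterer, possibly equal, be real over a compact set $Q\subset\mathbb S$. Put $\delta=\max_Q|\Delta q|$ and $\delta_1=\max_Q\|\Delta R\|$. Let $x_0,\dots,x_k$ be a real path starting on the first front over $Q$. Let $\varrho\ge0$ and*
$$\eta_i=C_1(\lambda^{-i}\delta+\lambda^{i-k}\varrho).$$
*Assume that $\delta+\varrho$ is less than a small constant and that $\operatorname{dist}(v_0,\partial Q)>\eta_0$.*

*(a) Suppose $c_i\ge2\eta_i$ for $1\le i\le k$. Then every $v$ with $|v-v_k|\le\varrho$ is the final velocity of a path with the same word, starting on the second front over $\operatorname{int}Q$. It satisfies $e_i\le\eta_i/2$ and $c_i'\ge c_i/2$. For $J=j_1\cdots j_k$,*
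$$|\Delta\log J|\le C\Big(\delta_1+\sum_{i=1}^k\eta_i/c_i\Big).$$

*(b) Suppose $h(x_i)>\eta_i$ for $0\le i<k$. Then (a) applies, the new path is real, and $|\Delta\log J|\le C(\delta_1+\sqrt{\delta+\varrho})$.*

*Proof.* (a) For $s\in[0,1]$ put $q^s=(1-s)q+sq'$. This map takes values in the convex body $K_0$ and satisfies (4). Let $v(s)$ be the arc from $v_k$ to $v$. We look for a path starting on the graph of $q^s$ over $\operatorname{int}Q$ and ending with velocity $v(s)$.

By Lemma 1 with $\delta=0$, the final velocity is a local diffeomorphism of that graph. So the set of $s$ admitting a solution is open. Comparing any solution with the given path by Lemma 1, we get $e_i\le\eta_i/2$ and $|\Delta c_i|\le\eta_i$ if $C_1$ is large. Thus the solution stays away from $\partial Q$, from tangential reflections, and from depth $\delta_*$. So the set of $s$ is also closed, and it contains $1$.

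The bound on $J$ follows from $|\Delta\log c_i|\le2\eta_i/c_i$, Lemma 2 and (F1).

(b) We have $c_{i+1}\ge\sqrt{\eta_i}\ge\sqrt{\eta_{i+1}/2}$, and $\sum\sqrt{\eta_i}\le C\sqrt{\delta+\varrho}$. The $i$-th segment moves by at most $\eta_i<h(x_i)$, so it meets no new scatterer. ∎

## 3. The growth estimate

A *cube of size $\varepsilon$* in $\mathbb S$ is the radial projection of a closed dyadic cube of side $\varepsilon$ in a face of $[-1,1]^d$. Sizes are always powers of $2$. A *cell* $W$ of size $\varepsilon$ is a front restricted to a cube $Q$ of size $\varepsilon$ over which it is real. Let $\nu_W$ be the image of normalized Lebesgue measure on $Q$ under $v\mapsto x(v)$.

For $N\ge1$ and $t\in(0,1]$ define
$$\mathrm{Bad}_t=\big\{x\in W:\ \operatorname{dist}(v,\partial Q)\le\sqrt t\,\varepsilon,\ \text{ or }\ h(T^kx)\le t\varepsilon\lambda^k\text{ for some }0\le k<N\big\}.$$
The next proposition replaces the complexity hypothesis. Until $N$ is fixed in Section 4, constants depending on $N$ carry a subscript.

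**Proposition 5.** *For every $N$ there is $\varepsilon_N>0$ such that every cell of size $\varepsilon\le\varepsilon_N$ satisfies*
$$\nu_W(\mathrm{Bad}_t)\le CN^{2m+1}\sqrt t\qquad\text{for all }t\in(0,1].$$

*Proof.* The strip along $\partial Q$ has measure $O(\sqrt t)$. For any other bad point let $k<N$ be the first time with $h(T^kx)\le t\varepsilon\lambda^k$. It suffices to bound the contribution of each $k$ by $CN^{2m}\sqrt t$.

Put $\eta=\sqrt t\,\varepsilon\lambda^N$. Using (7), choose $C_2$ so that a ray penetrating a scatterer to depth at most $\eta$ enters it with cosine at most $\frac12C_2\sqrt\eta$. Call a collision *grazing* if its cosine is at most $C_2\sqrt\eta$.

*Step 1: many grazing collisions.* By (F3), the points with at least $2m+1$ grazing collisions among the first $k$ have $\nu_W$-measure at most
$$C^N\varepsilon^{-m}(C_2\sqrt\eta)^{2m+1}\le C_N\,\varepsilon^{1/2}\,t^{(2m+1)/4}\le\sqrt t ,$$
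provided $\varepsilon_N$ is small. Discard these points. For each word $a$ of length $k$, let $A_a$ be the set of remaining points with first bad time $k$ and word $a$.

*Step 2: thickening $A_a$.* For $x\in A_a$ apply Lemma 4(a) with equal fronts and $\varrho=\sqrt t\,\varepsilon\lambda^k/C_1$. Then $\eta_i=\sqrt t\,\varepsilon\lambda^i$. Since $k$ is the first bad time, $c_i^2>t\varepsilon\lambda^{i-1}$ for $1\le i\le k$. Hence
$$\sum_{i=1}^k\eta_i/c_i\le\sum_{i=1}^k(\varepsilon\lambda^{i+1})^{1/2}\le\tfrac12$$
for small $\varepsilon_N$, uniformly in $t$. So every velocity in the ball $B(v_k,\varrho)$ is reached by a path from $W$ with word $a$, not necessarily real. On this ball $J$ is constant up to a factor $C$.

Cover the final velocities of $A_a$ by such balls, centred at a maximal $\varrho$-separated subset. The balls have bounded overlap. By Lemma 3, the final velocities of $A_a$ fill a fraction at most $Ct\varepsilon\lambda^k/\varrho\le C\sqrt t$ of each ball. Let $\tilde A_a\subset W$ be the set of starting points of the paths with word $a$ that end in these balls. Pulling back gives
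$$\nu_W(A_a)\le C\sqrt t\;\nu_W(\tilde A_a).\tag{8}$$

*Step 3: overlap of the sets $\tilde A_a$.* Let $y\in\tilde A_a$. The path from $y$ with word $a$ is $\eta$-close to a real path from $A_a$. So it crosses scatterers only at depth at most $\eta$.

Call an encounter of this path with a scatterer *optional* if the cosine at entry is at most $\frac12C_2\sqrt\eta$. At every other encounter the path must reflect. Since $c_i'\ge c_i/2$, it reflects at no more than $2m$ optional encounters. There are at most $CN$ encounters in total.

Given $y$ and $k$, the path is determined by the ordinal numbers of the optional encounters at which it reflects. Therefore $y$ belongs to at most $CN^{2m}$ of the sets $\tilde A_a$. Summing (8) over $a$ completes the proof. ∎

Letting $t\to0$ shows that $T^N$ is defined $\nu_W$-almost everywhere. The measure $T^N_*\nu_W$ is carried by the fronts obtained by prolonging that of $W$ by words $a$ of length $N$. On each it has a density $\rho_a(v)$, equal to $J/|Q|$ on the open set of velocities reached by real paths from $\operatorname{int}Q$, and to zero elsewhere.

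For a lower semicontinuous $\rho\ge0$, let $\rho^{(u)}$ be the function equal on each cube of size $u$ to the minimum of $\rho$ on that cube. Then $\rho^{(u)}\uparrow\rho$ almost everywhere as $u\downarrow0$.

**Corollary 6.** *If $\varepsilon\le\varepsilon_N$, then for every size $u$,*
$$\sum_a\int(\rho_a-\rho_a^{(u)})\le\vartheta_N\sqrt{u/\varepsilon},\qquad\vartheta_N=CN^{2m+1}\lambda^{-N/2}.$$

*Proof.* Put $t=Cu/(\varepsilon\lambda^N)$ with $C$ large. We may assume $t\le1$, and we take $\varepsilon_N\lambda^N$ small. For $x\notin\mathrm{Bad}_t$, Lemma 4(b) gives $\rho_a\ge(1-C\sqrt u)\rho_a(v_N)$ on the whole cube of size $u$ containing $v_N$. The sum is therefore at most $\nu_W(\mathrm{Bad}_t)+C\sqrt t$. ∎

## 4. Decomposing and matching cells

Fix a size $r\le\varepsilon_N$, called the *cap*, and a cell $W$ of size $\varepsilon\le r$. The identity
$$\rho_a=\rho_a^{(r)}+\sum_{u<r}\big(\rho_a^{(u)}-\rho_a^{(2u)}\big)\tag{9}$$
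expresses $\rho_a$ as a nonnegative combination of indicators of cubes on which $\rho_a>0$. So $T^N_*\nu_W=\mathbb E\,\nu_{W_1}$ for a random cell $W_1$ of size $\varepsilon_1\le r$, called a *child* of $W$. Iterating gives a Markov chain $W_n$, of sizes $\varepsilon_n$, with $T^{Nn}_*\nu_W=\mathbb E\,\nu_{W_n}$.

Two cells are *comparable* if they lie on the same scatterer over the same cube $Q$. For such cells put
$$\mathfrak d(W,W')=\max_Q\big(|\Delta q|/\varepsilon+\|\Delta R\|\big).$$
Set $\beta=1/5$.

**Proposition 7.** *If $N$ is large enough, the following holds for every cap $r$ and all cells of size $\varepsilon\le r$.*

*(a) $\mathbb E[(\varepsilon/\varepsilon_1)^\beta;\ \varepsilon_1<r]\le\frac12$.*

*(b) Let $W,W'$ be comparable, with $\mathfrak d=\mathfrak d(W,W')>0$. There are decompositions into cells of size at most $r$,*
$$T^N_*\nu_W=\sum_ip_i\nu_{W_i}+\sum_j\tilde p_j\nu_{\tilde W_j},\qquad T^N_*\nu_{W'}=\sum_ip_i\nu_{W_i'}+\sum_j\tilde p_j'\nu_{\tilde W_j'}.$$
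*The matched children $W_i,W_i'$ are comparable and have the same last $N$ symbols. Their sizes $\varepsilon_i$ and distances $\mathfrak d_i$ satisfy*
$$\sum_ip_i(1+\varepsilon/\varepsilon_i)^\beta\mathfrak d_i^\beta\le\tfrac12\mathfrak d^\beta,\qquad\sum_ip_i(1+\varepsilon/\varepsilon_i)^\beta\le C.$$
*The unmatched children satisfy $\sum_j\tilde p_j(1+\varepsilon/\tilde\varepsilon_j)^\beta\le C_N\mathfrak d^\beta$, and likewise for $W'$.*

*Matched children occur only if $\mathfrak d<1$. The two paths ending in $W_i$ and $W_i'$ with the same velocity satisfy*
$$e_l\le C\lambda^{-l}\varepsilon\mathfrak d\qquad(0\le l\le N).\tag{10}$$

*Proof.* (a) By Corollary 6, $\mathbb P(\varepsilon_1<u)\le\vartheta_N\sqrt{u/\varepsilon}$ for $u\le r$. For $s\in\{\beta,2\beta\}$, summation over sizes gives
$$\sum_u(2\varepsilon/u)^s\min\big(1,2\vartheta_N\sqrt{u/\varepsilon}\big)\le C\vartheta_N^{2s}.\tag{11}$$
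This proves (a), since $\vartheta_N\to0$.

(b) If $\mathfrak d\ge1/C_1$, leave everything unmatched and use (a). Otherwise put $t=C_1\mathfrak d$. Lemma 4(b) with $\varrho=0$ applies outside $\mathrm{Bad}_t$, and gives $\rho_a'(v_N)\ge(1-C\sqrt{\mathfrak d})\rho_a(v_N)$. So $\bar\rho_a=\min(\rho_a,\rho_a')$ satisfies
$$\sum_a\int\bar\rho_a\ge1-C_N\sqrt{\mathfrak d}.$$
Since $\bar\rho_a^{(u)}=\min(\rho_a^{(u)},\rho_a'^{(u)})$, Corollary 6 holds for $\bar\rho_a$ with $2\vartheta_N$.

Take the size $u_0\in(\varepsilon\mathfrak d/2,\varepsilon\mathfrak d]$ and write
$$\rho_a=\bar\rho_a^{(u_0)}+\big(\rho_a^{(u_0)}-\bar\rho_a^{(u_0)}\big)+\big(\rho_a-\rho_a^{(u_0)}\big).$$
Do the same for $\rho_a'$. The middle term consists of cubes of size $u_0$, with total mass at most $C_N\sqrt{\mathfrak d}$. The last term is a tail of (9). These two terms give the unmatched children. Their weighted mass is at most $C_N\mathfrak d^{1/2-\beta}\le C_N\mathfrak d^\beta$.

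The first term is common to both cells. Decomposing it as in (9) gives the matched children. By (11), $\sum p_i(1+\varepsilon/\varepsilon_i)^{2\beta}\le C$. Lemma 1 gives (10), and Lemma 2 then gives $\mathfrak d_i\le C\lambda^{-N}(1+\varepsilon/\varepsilon_i)\mathfrak d$. The claim follows for large $N$. ∎

Fix such an $N$ and a size $\varepsilon_*\le\varepsilon_N$. Constants may now depend on $N$, but not on the cap $r\le\varepsilon_*$. With $V(W)=(r/\varepsilon)^\beta$, part (a) gives
$$\mathbb E\,V(W_n)\le2^{-n}V(W)+2.\tag{12}$$
The measure $\mu$ is an average of point sources with the Lipschitz density $\max(c,0)$. Applying (9) to this density shows that
$$\mu\text{ is a mixture of measures }\nu_W\text{ with }\mathbb E\,V(W)\le C.\tag{13}$$

**Corollary 8.** *For cells of size $\varepsilon\le\varepsilon_*$:*

*(a) $\nu_W(h\circ T^k\le\eta)\le C(\eta/\varepsilon)^\beta$ for all $k\ge0$ and $\eta>0$.*

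*(b) If $F$ is a bounded function of the future and $W,W'$ are comparable, then $|\nu_W(F)-\nu_{W'}(F)|\le C\,\mathfrak d(W,W')^\beta\sup|F|$.*

*Proof.* (a) Write $k=Nn+j$ with $0\le j<N$, and use the cap $r=\varepsilon$. Proposition 5 gives $\nu_{W_n}(h\circ T^j\le\eta)\le C(\eta/\varepsilon_n)^\beta$. Apply (12).

(b) Let $B_n$ be the best constant for functions of $a_0,\dots,a_{Nn-1}$. Then $B_0=0$, and Proposition 7(b) gives $B_{n+1}\le\frac12B_n+C$. Let $n\to\infty$. ∎

## 5. Ergodicity and mixing

The connected components of $M$ correspond to the scatterers modulo $\mathbb L$.

**Proposition 9.** *Suppose a measurable function agrees almost everywhere both with a function of the past and with a function of the future. Then it is almost everywhere constant on each component of $M$.*

*Proof.* It suffices to treat $1_E$, where $E$ is defined by the future and agrees almost everywhere with a set defined by the past. Call $z$ *forward regular* if $h(T^kz)>0$ for all $k\ge0$, and *backward regular* if $Iz$ is forward regular.

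*Step 1: $1_E$ is almost everywhere constant near a backward regular point $z$.*

Fix a small $\chi>0$, and then a large $L$. Choose a neighbourhood $O$ of $z$ such that, on $O$:

* the last $L$ symbols are constant;
* $c$ and the functions $h\circ T^k\circ I$, $k<L$, are bounded below;
* $(q(T^{-L}y),v(y))$ are coordinates.

Let $O'\Subset O$ be a connected neighbourhood of $z$. Write $\Sigma_n(x)$ for the front through $x$ with source $q(T^{-n}x)$. For small $\varepsilon$ and $y\in O'$, let $W_\varepsilon(y)$ be a cell of size $\varepsilon$ on $\Sigma_L(y)$ containing $y$. Put $\varphi_\varepsilon(y)=\nu_{W_\varepsilon(y)}(E)$. By Lebesgue's density theorem on each front, $\varphi_\varepsilon\to1_E$ almost everywhere.

Choose $A$ so that cubes of size $\varepsilon$ have diameter at most $(A-2)\varepsilon$. Fix $y\in O'$ and put
$$Y=\{x\in B(y,\chi\varepsilon):\ h(T^kIx)>C_1A\varepsilon\lambda^{-k}\text{ for all }k\ge0\}.$$
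We claim that $\mu(Y)>0$. The conditions with $k<L$ hold for small $\varepsilon$. The set $IB(y,\chi\varepsilon)$ contains an open family of point-source cells of size at least $\chi\varepsilon/C$. On each of them, by Corollary 8(a), the other conditions fail with probability at most $C\sum_{k\ge L}(\lambda^{-k}/\chi)^\beta<\frac12$. This proves the claim.

For $x\in Y$, time reversal shows that $h(T^{-k-1}x)$ and $c(T^{-k-1}x)^2$ exceed $C_1A\varepsilon\lambda^{-k}$ for all $k\ge0$. Apply Lemma 4(b) to the point source at time $-n$, with $\varrho=A\varepsilon$ and $Q$ a ball of radius $2\eta_0$. It shows that $\Sigma_n(x)$ is real over $B(v(x),A\varepsilon)$. It also shows that the conditional density of $\mu$ on $\Sigma_n(x)$, which is proportional to $(c\circ T^{-n})J$, is constant there up to a factor $C$.

Let $\pi_n(x,Z)$ be the proportion of this piece of $\Sigma_n(x)$ occupied by a set $Z$. Fubini's theorem on each front gives
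$$\int_Y\pi_n(x,Z)\,d\mu(x)\le C\mu(Z).$$
Take $Z=E\triangle E_n$, where $E_n$ depends on the last $n$ symbols and $\mu(Z)\to0$. The function $1_{E_n}$ is constant on the piece. So there are $n\ge L$ and $x\in Y$ for which $\pi_n(x,E)$ is within $\chi$ of some $\iota\in\{0,1\}$.

Now let $y'\in O'\cap B(y,\chi\varepsilon)$. By (F2), the cell $W_\varepsilon(y')$ and the cell of $\Sigma_n(x)$ over the same cube have $\mathfrak d\le C(\chi+\lambda^{-L})\le C\chi$. Corollary 8(b) gives $|\varphi_\varepsilon(y')-\iota|\le C\chi^\beta<\frac13$.

So the integer nearest to $\varphi_\varepsilon$ is locally constant on $O'$, hence constant. Letting $\varepsilon\to0$ completes Step 1. Applying it to $IE$ gives the same conclusion at forward regular points.

*Step 2: the remaining points have codimension two.*

A point that is neither forward nor backward regular is a common zero of two functions $h_K\circ T^k$ and $h_{K'}\circ T^l\circ I$, both $C^1$ near it. We show that their differentials are independent.

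The form $\omega$ from Lemma 2 is symplectic on $M$. It is preserved by $T$ and reversed by $I$. For $\xi=(\dot q,\dot v)$ put $D(\xi)=\langle\dot q,\dot v\rangle$. By (5),
$$D(dT\,\xi)\ge D(\xi),\qquad D(dI\,\xi)\ge-D(\xi).$$
By (6), the Hamiltonian vector of $h_K$ has, up to sign, $\dot v=\zeta$ and $P_v\dot q=-t\zeta$. So it has $D=-t<0$. Hence the Hamiltonian vector of $h_K\circ T^k$ has $D<0$, while that of $h_{K'}\circ T^l\circ I$ has $D>0$. They are therefore independent.

Thus the closed set of points near which $1_E$ is not almost everywhere constant lies in countably many submanifolds of codimension two. Such a set is null and does not disconnect a connected manifold. ∎

Join two scatterers in $\mathbb R^d$ by an edge if a real flight connects them. Each edge is realized by an open set of flights. The graph is connected, because a generic line through two given scatterers has no tangencies, and its gaps are real flights.

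The graph also contains a triangle. By (6), tangency conditions at different points of a line are independent. So some line is tangent to a given $K$ and to no other scatterer. Let $K',K''$ be the nearest scatterers it crosses on the two sides. Pushing the line slightly off $K$, and slightly into $K$, shows that $K,K',K''$ are pairwise adjacent.

**Corollary 10.** *$T$ is mixing.*

*Proof.* By Lemma 1, points with the same symbols $a_i$ for $|i|\le k$ are $C\lambda^{-k}$-close. So the symbols generate.

Let $E$ be a tail set. By (E2) and Proposition 9, both $E$ and $T^{-1}E$ are unions of components. Hence $1_E$ takes the same value on any two scatterers with a common neighbour. In a connected graph with a triangle, any two vertices are joined by a walk of even length. So $E$ is trivial, and (E2) applies. ∎

## 6. The spectral gap

We include a frequency $b\in\mathbb R$ for use in Section 7. Theorems A and C need only $b=0$. Write $\tau^{(n)}=\sum_{i<n}\tau\circ T^i$ and
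$$U_bF=e^{ib\tau^{(N)}}F\circ T^N .$$

Choose a representative of each scatterer modulo $\mathbb L$, and translate every cell onto a representative. For a cell over a cube $Q$ with centre $v_Q$, put
$$\psi_W(v)=\langle q(v),v\rangle-\int_{v_Q}^v\langle q,dv\rangle,\qquad\hat F(W)=\int e^{ib\psi_W}F\,d\nu_W .$$
The length of the path from the source has differential $\langle v,dq\rangle$. So the integral defining $\psi_W$ is independent of the route, and $\psi_W$ equals that length up to a constant. Consequently, for any child $W_1$, the quantity $\gamma=\psi_W+\tau^{(N)}-\psi_{W_1}\circ T^N$ is constant on $T^{-N}W_1$. Thus
$$\widehat{U_bF}(W)=\mathbb E\big[e^{ib\gamma}\hat F(W_1)\big].\tag{14}$$
The same identity holds for the decompositions of Proposition 7(b). For a subdivision of $Q$ into cubes $Q'$ we have
$$\hat F(W)=\sum_{Q'}\frac{|Q'|}{|Q|}\exp\Big(-ib\int_{v_Q}^{v_{Q'}}\langle q,dv\rangle\Big)\hat F(W|_{Q'}).\tag{15}$$

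For matched children we claim that
$$|\Delta\gamma|\le C\varepsilon^2\mathfrak d.\tag{16}$$
Evaluate both constants on the paths ending at the centre of the child's cube, and put $\delta=\varepsilon\mathfrak d$. By (10), $\Delta\tau_l=\langle\Delta q_{l+1}-\Delta q_l,v_l\rangle+O(\delta^2)$ and $\langle\Delta q_l,\mathbf n_l\rangle=O(\delta^2)$. Summation gives
$$\Delta\tau^{(N)}=\langle\Delta q_N,v_N\rangle-\langle\Delta q_0,v_0\rangle+O(\delta^2).$$
Hence
$$\Delta\gamma=\langle q_0',v_0-v_0'\rangle-\int_{v_0'}^{v_0}\langle q',dv\rangle-\int_{v_Q}^{v_0}\langle q-q',dv\rangle+O(\delta^2)=O(\delta^2+\varepsilon\delta),$$
which proves (16).

Let the cap satisfy $|b|r^2\le1$. Taking suprema over cells of size at most $r$, and over comparable pairs of them, define
$$|F|_0=\sup\frac{|\hat F(W)|}{V(W)},\qquad[F]=\sup\frac{|\hat F(W)-\hat F(W')|}{V(W)\,\mathfrak d(W,W')^\beta},\qquad|F|_{\rm top}=\sup_{\text{size }r}|\hat F(W)| .$$
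Proposition 7, with (12), (14) and (16), gives
$$|U_bF|_0\le\tfrac12|F|_0+|F|_{\rm top},\qquad|U_b^nF|_0\le3|F|_0,\qquad[U_bF]\le\tfrac12[F]+C_3|F|_0 .$$
In the last inequality, the term $C_3|F|_0$ collects the unmatched children and the phase errors $|b\Delta\gamma|\le C\mathfrak d$.

Put $\|F\|_{b,r}=|F|_0+[F]/(4C_3)$. Let $\mathcal B_{b,r}$ be the Banach space obtained by completing the bounded Borel functions of finite seminorm, modulo those of seminorm zero. Uniformly in $b$ and $r$,
$$\|U_bF\|_{b,r}\le\tfrac34\|F\|_{b,r}+|F|_{\rm top},\qquad\|U_b^n\|_{b,r}\le C.\tag{17}$$

By (4) and (F1), the cells of size $r$ form finitely many classes of comparable cells, each totally bounded for $\mathfrak d$. By Arzelà–Ascoli, restricting $\hat F$ to these cells is a compact operator. Iterating (17) and using (E1), we find that **$U_b$ has essential spectral radius at most $3/4$ on $\mathcal B_{b,r}$.**

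For $b=0$ we have $\hat F(W)=\nu_W(F)$, and (13) gives $|\mu(F)|\le C\|F\|_{0,r}$.

**Proposition 11.** *For $r=\varepsilon_*$ there is $\theta<1$ with $\|U_0^nF-\mu(F)\|_{0,r}\le C\theta^n\|F\|_{0,r}$.*

*Proof.* Let $F$ be bounded, of finite norm, with $\mu(F)=0$. Let $W$ have size $r$. Moving its source $p$ slightly along the scatterer gives cells over the same cube that are arbitrarily $\mathfrak d$-close to $W$. This is because $(p,v_0)\mapsto(p,v_n)$ is a local diffeomorphism.

The average of their measures over a small open set of sources is absolutely continuous. By Corollary 10, the integral of $U_0^nF$ against this average tends to zero. Since $[U_0^nF]$ is bounded, $\nu_W(U_0^nF)\to0$. By total boundedness $|U_0^nF|_{\rm top}\to0$, and then (17) gives $\|U_0^nF\|_{0,r}\to0$.

By density, $U_0^n\to0$ strongly on $\ker\mu$. So $U_0$ has no eigenvalue of modulus at least $1$ there. As its essential spectral radius is less than $1$, so is its spectral radius on $\ker\mu$. ∎

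**Proof of Theorem A.** For each $A$ there is a function $F_A$ of the future, with values $\pm1$, such that
$$\sum_B|\mu(A\cap B)-\mu(A)\mu(B)|=\int_A(F_A-\mu(F_A))\circ T^n\,d\mu .$$
By (12) and (13), $\mu=T^{Nk}_*\mu$ is a mixture of cells with $\mathbb EV\le C$, each contained in a single $A$. By Corollary 8(b), functions of the future bounded by $1$ have norm at most $C$. Proposition 11 now bounds the sum over $A$ by $C\theta^{\lfloor n/N\rfloor}$.

The Bernoulli property follows from (E3). By Lemma 1, an $\alpha$-Hölder function is uniformly within $C\lambda^{-\alpha k}$ of a function of $(a_i)_{|i|\le k}$. Taking $k=\lfloor n/3\rfloor$ gives exponential decay of correlations. ∎

**Proof of Theorem C.** Let $z(K)\in\mathbb L$ be the translation taking the representative of $K$ to $K$. Put $X=z(K_1)-z(K_0)$. This is a function of $a_0$, and it is centred because $X\circ I\circ T=-X$.

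The displacement after $n$ collisions is $\sum_{i<n}X\circ T^i+O(1)$. Also $\tau^{(n)}/n\to\mu(\tau)$ almost surely. Theorem A, (E4) and a change of time give the Brownian limit.

Suppose the variance vanishes in a direction $e\ne0$. Correlations decay exponentially, so the Birkhoff sums $S_n$ of $\langle X,e\rangle$ are bounded in $L^2$. Hence $\langle X,e\rangle=u\circ T-u$ for a centred $u\in L^2$. By the mean ergodic theorem,
$$u=-\lim\frac1n\sum_{k<n}S_k=\lim\frac1n\sum_{k<n}S_k\circ T^{-k}.$$
So $u$ is a function of the future and also of the past. By Proposition 9 it is a periodic function $u(K_0)$ of the scatterer. Then $\langle z(K),e\rangle-u(K)$ takes equal values on adjacent scatterers. It is therefore constant, although it is unbounded. This contradiction proves nondegeneracy. ∎

## 7. The flow

### 7.1 Two lemmas

Lipschitz norms include the supremum norm.

**Lemma 12.** *Uniformly for $|b|r^2\le1$:*

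*(a) The norms $\|\cdot\|_{b,r}$ and $\|\cdot\|_{0,r}$ agree up to a factor $C(1+|b|)$.*

*(b) If, on each word, $\Psi$ is a Lipschitz function of $(x,Tx,\dots,T^Nx)$, then $F\mapsto\Psi\cdot F\circ T^N$ has norm at most $C\|\Psi\|_{\rm Lip}$ on $\mathcal B_{0,r}$.*

*Proof.* Let $W,W'$ be comparable. Let $\varphi,\varphi'$ be functions of $v$ with Lipschitz norm at most $1$. We claim that
$$\begin{aligned}|\widehat{\varphi F}(W)|&\le CV(W)\|F\|_{b,r},\\|\widehat{\varphi F}(W)-\widehat{\varphi'F}(W')|&\le CV(W)\|F\|_{b,r}\big(\mathfrak d^\beta+\|\Delta\varphi\|_\infty^\beta\big).\end{aligned}\tag{18}$$
Expand $\varphi=\sum_{u\le\varepsilon}\varphi_u$ in martingale differences, with $\varphi_u$ constant on cubes of size $u$. Then
$$|\varphi_u|\le Cu/\varepsilon,\qquad|\Delta\varphi_u|\le C(u/\varepsilon)^{1-\beta}\|\Delta\varphi\|_\infty^\beta .$$
Apply (15) to each term. Passing to a subcube of size $u$ multiplies $V$ by $(\varepsilon/u)^\beta$, and $\mathfrak d$ by at most $\varepsilon/u$. The phase factors for $W$ and $W'$ differ by at most $C\min(1,\mathfrak d)$. The sum over $u$ converges because $2\beta<1$. This proves (18).

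For (a), apply (18) to $e^{\pm ib\psi_W}$, noting that $|\psi_W-\psi_{W'}|\le C\mathfrak d$.

For (b), Lemma 1 shows that $\Psi\circ T^{-N}$ is Lipschitz on each child. By (10), its values on matched children differ by at most $C\mathfrak d\|\Psi\|_{\rm Lip}$. Apply (18) and Proposition 7. ∎

**Lemma 13.** *There is $C_4$ such that, if $l\ge1$ and $C_4^l\le r^{-1/16}$, then for $x$ outside a set $Y_0$ with $\mu(Y_0)\le r^{1/16}$, all points of $B(x,\sqrt r)$ have the same last $l$ symbols.*

*Proof.* Since $I$ is bi-Lipschitz, we may treat the first $l$ symbols and balls of radius $C\sqrt r$. Put $u=r^{1/8}$. Lemma 3 and (F3), applied to point sources, give together with the invariance of $\mu$
$$\mu\big(\min_{i<l}h\circ T^i\le u\big)\le Clu,\qquad\mu(c_1\cdots c_l\le u)\le C^lu .$$

Suppose $|x-x'|\le h(x)^2/C$. By (7), the ray from $x'$ enters $K_1(x)$ with cosine comparable to $c(Tx)$. The entry point moves by at most $C|x-x'|/c(Tx)<h(x)/2$. So $x'$ has the same symbol as $x$, and $|Tx-Tx'|\le C|x-x'|/c(Tx)$.

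For $x$ outside the two exceptional sets, induction gives $|T^ix-T^ix'|\le C^{i+1}\sqrt r/u\le u^2/C$ for all $i<l$. ∎

### 7.2 High frequencies

**Proposition 14.** *There are $b_1,\alpha_1>0$ such that, if $|b|\ge b_1$ and $\frac14<|b|r^2\le1$, then $\|U_b^k\|_{b,r}\le C|b|e^{-\alpha_1k}$ for all $k\ge0$.*

*Proof.* Let $\|F\|_{b,r}\le1$ and let $W$ have size $r$. We show that for some $\alpha_0>0$,
$$|\widehat{U_b^nF}(W)|\le Cr^{\alpha_0}\qquad\text{for all }n\ge C\log|b|.\tag{19}$$
Together with (17), this gives $\|U_b^{n}\|_{b,r}\le|b|^{-\alpha'}$ for some $\alpha'\in(0,1)$ and some $n\le C\log|b|$. Iterating this bound proves the proposition.

Let $l$ be the integer part of a small multiple of $\log(1/r)$, so that $C_4^l\le r^{-1/16}$ and $\lambda^{-l/8}\ge r^{1/10}$. Let $\sigma\in[\lambda^{-l/8},2\lambda^{-l/8})$ be a power of $2$, and put $s=r\sigma^{-3}$. Then $\sigma$ is at most a positive power of $r$, and $s\le r^{7/10}$.

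*Step 1: cells of size $s$.* Decompose $\nu=T^{Nn}_*\nu_W$ using the larger cap $\varepsilon_*$. By (12), $\mathbb E(s/\varepsilon_n)^\beta\le Cs^\beta$. So the cells smaller than $s$ contribute $O(s^\beta)$ to the iterate of (14). Subdividing the others, we obtain cells $W_j$ of size $s$ with
$$|\widehat{U_b^nF}(W)|\le\sum_jp_j|\hat F(W_j)|+Cs^\beta,\qquad\sum_jp_j\nu_{W_j}\le\nu .$$

Lipschitz functions satisfy $\|f\|_{0,\varepsilon_*}\le C\|f\|_{\rm Lip}$. Apply Proposition 11 to a Lipschitz cutoff of a Borel set $Y$. For $n\ge C\log|b|$ this gives
$$\nu(Y)\le\mu(r^2\text{-neighbourhood of }Y)+r^{4m}.\tag{20}$$

*Step 2: classes.* Discard the $W_j$ whose $r^2$-neighbourhood lies in $Y_0$. By (20) their total weight is $O(r^{1/16})$, and $|\hat F(W_j)|\le1$ by (15).

Group the remaining cells into at most $Cs^{-m}(\sigma r)^{-m}$ classes. Within a class, the cells lie on one scatterer over one cube $Q$, and their points $q(v_Q)$ lie in a set of diameter $\sigma r$. By Lemma 13 they have the same last $l$ symbols.

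Fix a cell $W^\circ$ in the class, with graph $q^\circ$. For another member $W_j$ with graph $q$, put $y_j=q(v_Q)-q^\circ(v_Q)$. By (F2), on $Q$ we have
$$|q-q^\circ-y_j|\le C\sigma^8s,\qquad\|R-R^\circ\|\le C\sigma^8.$$
On each subcube $Q'$ of size $r$, the two cells thus have $\mathfrak d\le C\sigma$. So $\hat F(W_j|_{Q'})=\hat F(W^\circ|_{Q'})+O(\sigma^\beta)$. With $P=P_{v_Q}$, we also have for $v\in Q'$
$$b\int_{v_Q}^{v_{Q'}}\langle q-q^\circ,dv\rangle=b\langle Py_j,v\rangle+O\big(|b|(\sigma^8s^2+\sigma r^2+\sigma rs^2)\big)=b\langle Py_j,v\rangle+O(\sigma).$$
Formula (15) now gives
$$\hat F(W_j)=\Gamma(Py_j)+O(\sigma^\beta),\qquad\Gamma(y)=\frac1{|Q|}\int_Qe^{-ib\langle y,v\rangle}f(v)\,dv\quad(y\in v_Q^\perp).$$
Here $|f|\le1$, and $f$ depends on $W^\circ$ but not on $j$.

*Step 3: averaging.* Plancherel's theorem in the chart $P$ gives $\int|\Gamma|^2\le C(|b|s)^{-m}\le C(\sigma^3r)^m$. By Cauchy–Schwarz,
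$$\int_{|y|\le2\sigma r}|\Gamma|\le C\sigma(\sigma r)^m.\tag{21}$$
Put $\varrho=\sigma^4r\ge r^2$. Since $\Gamma$ is $C|b|s$-Lipschitz, it varies by $O(\sigma)$ on balls of radius $\varrho$.

Consider the cells of the class with $Pq(v_Q)$ in a given ball $B(y_*,\varrho)$. Each gives mass at least $(\varrho/s)^m/C$ to the set
$$\{|v-v_Q|\le\varrho,\ |Pq-y_*|\le C\varrho\}.$$
The $r^2$-neighbourhood of this set has $\mu$-measure $O(\varrho^{2m})$, because for fixed $v$ the measure $c\,dq$ is Lebesgue measure in $P_vq$. By (20), these cells have total weight at most $Cs^m\varrho^m$.

Summing over balls and using (21), each class satisfies $\sum_jp_j|\Gamma(Py_j)|\le C\sigma s^m(\sigma r)^m$. Summing over classes gives
$$|\widehat{U_b^nF}(W)|\le C(\sigma^\beta+s^\beta+r^{1/16}),$$
which proves (19). ∎

### 7.3 Proof of Theorem B

By approximation it suffices to treat $f,g$ with Lipschitz norm at most $1$ and $\int g\,d\mathrm{vol}=0$. Put
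$$\mathcal C(t)=\int f\cdot g\circ\Phi^t\,d\mathrm{vol},\qquad\mathcal L(z)=\int_0^\infty e^{izt}\mathcal C(t)\,dt\quad(\operatorname{Im}z>0).$$
On $M$ define
$$f_z=\int_0^\tau e^{-izu}f(q+uv,v)\,du,\qquad g_z=\int_0^\tau e^{izu}g(q+uv,v)\,du,\qquad\tilde g_z=\sum_{j<N}e^{iz\tau^{(j)}}g_z\circ T^j .$$
Sorting trajectories by their number of collisions gives
$$\mathcal L(z)=\mathcal L_0(z)+\frac1{\mu(\tau)}\sum_{k\ge0}\ell_k(z),\qquad\ell_k(z)=\mu\big(f_z\,U_z^{k+1}\tilde g_z\big).$$
The term $\mathcal L_0$ accounts for fewer than $N$ collisions. It is entire and bounded in horizontal strips.

*Large frequencies.* Lemma 12(b) bounds $\tilde g_b$ and the functional $F\mapsto\mu(f_bU_bF)$ by $C(1+|b|)$, in $\mathcal B_{0,r}$ and its dual. With Lemma 12(a) and Proposition 14 we obtain
$$|\ell_k(b)|\le C|b|^5e^{-\alpha_1k}\qquad(b\in\mathbb R,\ |b|\ge b_1).$$
Each $\ell_k$ is entire, and $|\ell_k(z)|\le Ce^{N\tau^*k|\operatorname{Im}z|}$ for $|\operatorname{Im}z|\le1$.

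Apply the two-constants theorem to $\ell_k(z)e^{\pm iN\tau^*kz}$ on upper and lower half-discs of radius $1$. It gives $\alpha_2>0$ such that $|\ell_k(z)|\le C|z|^5e^{-\alpha_1k/4}$ when $|\operatorname{Re}z|\ge b_1+1$ and $|\operatorname{Im}z|\le\alpha_2$. So $\mathcal L$ extends holomorphically to that region, with $|\mathcal L(z)|\le C|z|^5$.

*Bounded frequencies.* Fix a cap $r_0$ with $b_0:=r_0^{-2}\ge b_1+2$. By Lemma 12(b), the objects $U_z$, $\tilde g_z$ and $F\mapsto\mu(f_zU_zF)$ are entire in $z$ on the fixed space $\mathcal B_{0,r_0}$.

By Lemma 12(a) and Section 6, $1-U_z$ is Fredholm for $z\in[-b_0,b_0]$, hence on a neighbourhood of that segment. At $z=b_0$ the spectral radius of $U_z$ is less than $1$. By the analytic Fredholm theorem, $(1-U_z)^{-1}$ is meromorphic near the segment, and it continues $\mathcal L$ there. Decrease $\alpha_2$, independently of $f$ and $g$, so that all its poles with $|\operatorname{Re}z|\le b_0$ and $|\operatorname{Im}z|\le\alpha_2$ are real.

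*No real poles.* Since $\mathcal C$ is bounded, real poles of $\mathcal L$ are simple. By the spectral theorem,
$$\lim_{y\downarrow0}y\,\mathcal L(b+iy)=\int f\cdot\Pi_bg\,d\mathrm{vol},$$
where $\Pi_b$ projects onto the functions with $u\circ\Phi^t=e^{-ibt}u$. For large $|b|$ the limit vanishes for all $f,g$, so $\Pi_b=0$.

The flow is ergodic because $T$ is. Its eigenfunctions therefore have constant modulus, and their powers are again eigenfunctions. Hence $\Pi_b=0$ for every $b\ne0$. Also $\Pi_0g=0$. So $\mathcal L$ is holomorphic on $|\operatorname{Im}z|\le\alpha_2$. On the line $\operatorname{Im}z=-\alpha_2$ it satisfies $|\mathcal L(z)|\le C(1+|z|)^5$, uniformly in $f,g$.

*Inversion.* Convolve $\mathcal C1_{t\ge0}$ with a smooth probability density rescaled to $[0,\eta]$, where $\eta\le1$. This multiplies $\mathcal L(z)$ by a function of size $O((1+\eta|z|)^{-7})$. Moving the inversion contour to $\operatorname{Im}z=-\alpha_2$ bounds the convolution at time $t$ by $C\eta^{-7}e^{-\alpha_2t}$.

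Since $\|g\circ\Phi^u-g\|_{L^1}\le C|u|$, the function $\mathcal C$ is Lipschitz. So for $t\ge1$,
$$|\mathcal C(t)|\le C\eta+C\eta^{-7}e^{-\alpha_2t}.$$
Taking $\eta=e^{-\alpha_2t/8}$ completes the proof. ∎

## References

* [Ba] P. Batchourine, *On the structure of the singularity manifolds of dispersing billiards*, arXiv:math/0505620.
* [BBT] P. Bachurin, P. Bálint, I. P. Tóth, *Local ergodicity for systems with growth properties including multi-dimensional dispersing billiards*, Israel J. Math. 167 (2008).
* [BCST1] P. Bálint, N. Chernov, D. Szász, I. P. Tóth, *Multi-dimensional semi-dispersing billiards: singularities and the fundamental theorem*, Ann. Henri Poincaré 3 (2002).
* [BCST2] P. Bálint, N. Chernov, D. Szász, I. P. Tóth, *Geometry of multi-dimensional dispersing billiards*, Astérisque 286 (2003).
* [BDL] V. Baladi, M. Demers, C. Liverani, *Exponential decay of correlations for finite horizon Sinai billiard flows*, Invent. Math. 211 (2018).
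* [BG] V. Baladi, S. Gouëzel, *Banach spaces for piecewise cone hyperbolic maps*, J. Mod. Dyn. 4 (2010).
* [BS] L. Bunimovich, Ya. Sinai, *Statistical properties of Lorentz gas with periodic configuration of scatterers*, Comm. Math. Phys. 78 (1981).
* [BT1] P. Bálint, I. P. Tóth, *Exponential decay of correlations in multi-dimensional dispersing billiards*, Ann. Henri Poincaré 9 (2008).
* [BT2] P. Bálint, I. P. Tóth, *Example for exponential growth of complexity in a finite horizon multi-dimensional dispersing billiard*, Nonlinearity 25 (2012).
* [CD] N. Chernov, D. Dolgopyat, *Brownian Brownian motion I*, Mem. Amer. Math. Soc. 198 (2009).
* [Ch] N. Chernov, *Statistical properties of the periodic Lorentz gas. Multidimensional case*, J. Stat. Phys. 74 (1994).
* [De] C. Dettmann, *Diffusion in the Lorentz gas*, arXiv:1402.7010.
* [DL1] M. Demers, C. Liverani, *Stability of statistical properties in two-dimensional piecewise hyperbolic maps*, Trans. Amer. Math. Soc. 360 (2008).
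* [DL2] M. Demers, C. Liverani, *Recent progress in the application of transfer operators to dispersing billiards*, arXiv:2606.10155.
* [Do] D. Dolgopyat, *On decay of correlations in Anosov flows*, Ann. of Math. 147 (1998).
* [Es] P. Eslami, *An explicit three-dimensional dispersing billiard with finite horizon*, arXiv:2611.25175.
* [FO] N. Friedman, D. Ornstein, *On isomorphism of weak Bernoulli transformations*, Adv. Math. 5 (1970).
* [He] H. Hennion, *Sur un théorème spectral et son application aux noyaux lipchitziens*, Proc. Amer. Math. Soc. 118 (1993).
* [KP] J. Kuelbs, W. Philipp, *Almost sure invariance principles for partial sums of mixing B-valued random variables*, Ann. Probab. 8 (1980).
* [Li] C. Liverani, *On contact Anosov flows*, Ann. of Math. 159 (2004).
* [LW] C. Liverani, M. Wojtkowski, *Ergodicity in Hamiltonian systems*, Dynamics Reported 4 (1995).
* [NT] P. Nándori, I. P. Tóth, *Explicit examples of dispersing billiards on the torus with finite horizon and no corner points*, arXiv:2612.15017.
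* [RS] V. Rokhlin, Ya. Sinai, *Construction and properties of invariant measurable partitions*, Dokl. Akad. Nauk SSSR 141 (1961).
* [SC] Ya. Sinai, N. Chernov, *Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls*, Russian Math. Surveys 42 (1987).
* [Si] Ya. Sinai, *Dynamical systems with elastic reflections*, Russian Math. Surveys 25 (1970).
* [Ts] M. Tsujii, *Quasi-compactness of transfer operators for contact Anosov flows*, Nonlinearity 23 (2010).
* [Yo] L.-S. Young, *Statistical properties of dynamical systems with some hyperbolicity*, Ann. of Math. 147 (1998).
* [Zw] R. Zweimüller, *Mixing limit theorems for ergodic transformations*, J. Theoret. Probab. 20 (2007).
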